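\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newenvironment{proofof}[1]{\par\medskip\noindent{\sc Proof of #1.}\ }{\hfill$\Box$\par\medskip}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\hm}{\mathfrak m}

\begin{document}
\title{On limit theorems for continued fractions\\ under measures of positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the main limit theorems for continued fractions survive when Lebesgue measure is replaced by any ergodic measure of positive entropy for $x\mapsto mx\bmod 1$. Almost every point has the Gauss--Kuzmin statistics, Khinchine's approximation theorem holds, and sums of functionals of the partial quotients have the same limit laws as under the Gauss measure. No mixing and no self-similarity is assumed.
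\end{abstract}

\section{Introduction and results}

Fix an integer $m\geq2$. An irrational $x\in(0,1)$ has the two expansions
\[
x=\frac1{a_1(x)+}\,\frac1{a_2(x)+}\,\frac1{a_3(x)+}\cdots=\sum_{k\geq1}x_km^{-k}.
\]
We call the $a_k$ partial quotients and the $x_k$ digits. The denominators of the convergents are $q_0=1,q_1,q_2,\ldots$\,. Write $\lambda$ for Lebesgue measure, ${\rm P}$ for the Gauss measure $dx/((1+x)\ln2)$, and ${\rm E}$ for expectation under ${\rm P}$.

Under ${\rm P}$ the sequence $\{a_k\}$ is stationary and mixes exponentially fast, and its limit theory closely follows that of i.i.d.\ variables (see \cite{Kh}, \cite{IK}, \cite{Sz}). We ask what remains of this theory when $x$ is produced by choosing its digits at random.

Throughout, {\em $\mu$ is a probability measure on $[0,1)$ which is invariant and ergodic for $Tx=mx\bmod1$ and has entropy $h>0$}. In other words, the digits form an arbitrary stationary ergodic sequence that is not determined by its past. Such a measure has no atoms, and it is singular unless $\mu=\lambda$. Rational points will be ignored.

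Our first result gives the strong laws.

\begin{theorem}\label{t1}
Let $f:{\mathbb N}\to{\mathbb R}$ satisfy ${\rm E}|f(a_1)|<\infty$. For $\mu$-almost every $x$, each word $(j_1,\ldots,j_r)$ occurs in $\{a_k(x)\}$ with limiting frequency ${\rm P}[a_1=j_1,\ldots,a_r=j_r]$, and
\[
\frac1n\sum_{k=1}^nf(a_k)\to{\rm E}[f(a_1)],\qquad \frac1n\ln q_n\to\frac{\pi^2}{12\ln2}.
\]
\end{theorem}

This is the continued fraction counterpart of Host's theorem, by which $\mu$-almost every $x$ is normal in every base multiplicatively independent of $m$ (Cf.\ \cite{Ho}, \cite{HS}). Under our hypothesis Einsiedler, Fishman and Shapira \cite{EFS} showed that almost surely every word occurs. Shi \cite{Shi} identified, up to loss of mass, the limits of the corresponding orbit averages after integration over $\mu$. The frequencies were obtained by Simmons and Weiss \cite{SW} for self-similar measures, which include the case of i.i.d.\ digits; see \cite{PS} for Markov measures.

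The second result is motivated by Mahler's question \cite{Ma} on rational approximation in the Cantor set. Here $\|\cdot\|$ is the distance to the nearest integer.

\begin{theorem}\label{t2}
Let $\psi:(0,\infty)\to(0,\infty)$ be non-increasing. The set of $x$ such that $\|qx\|<\psi(q)$ for infinitely many $q\in{\mathbb N}$ has $\mu$-measure $0$ if $\sum_q\psi(q)<\infty$, and $\mu$-measure $1$ otherwise.
\end{theorem}

Khalil and L\"uthi \cite{KL} proved this dichotomy for certain self-similar measures of large dimension, and B\'enard, He and Zhang \cite{BHZ} for all self-similar measures on the line. Theorem \ref{t2} needs an integer base, but it allows arbitrary stationary dependence between the digits.

The third result concerns convergence in law. Such statements usually require some mixing, and the digits themselves need not obey any central limit theorem under $\mu$. For the partial quotients no further condition is needed.

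\begin{theorem}\label{t3}
Let $f:{\mathbb N}\to{\mathbb R}$, $c_n>0$ and $d_n\in{\mathbb R}$ be arbitrary. The sequence $c_n^{-1}(\sum_{k=1}^nf(a_k)-d_n)$ converges in law under $\mu$ if and only if it converges in law under ${\rm P}$, and then the two limits coincide.
\end{theorem}

Szewczak characterized the weak law of large numbers and the domain of attraction of the normal law under ${\rm P}$ (Theorems 1 and 3 in \cite{Sz}). By Theorem \ref{t3} both characterizations hold for every $\mu$.

\begin{corollary}\label{c1}
Let $f$ be non-constant and $S_n=\sum_{k=1}^nf(a_k)$.

{\rm(i)} Given $c_n\to\infty$, there are $d_n$ with $c_n^{-1}(S_n-d_n)\to0$ in $\mu$-probability if and only if $n{\rm E}[\min\{1,f^2(a_1)/c_n^2\}]\to0$.

{\rm(ii)} There are $c_n,d_n$ such that the law of $c_n^{-1}(S_n-d_n)$ under $\mu$ tends to ${\cal N}(0,1)$ if and only if ${\rm E}[f^2(a_1)I_{[|f(a_1)|\leq y]}]$ varies slowly as $y\to\infty$.
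\end{corollary}

For example, $(n\log_2n)^{-1}\sum_{k\leq n}a_k\to1$ in $\mu$-probability, and $n^{-1}\sum_{k\leq n}a_k-\log_2n$ has L\'evy's stable limit law under $\mu$. To our knowledge none of the three theorems was known for general measures of positive entropy.

All three follow from Proposition \ref{main}, whose idea is as follows. Cut the first digits into a bounded number of blocks of length $n$. The relative entropy of $\mu$ with respect to the measure that makes these blocks independent is $o(n)$. For independent blocks we prove exponentially fast equidistribution in the space of lattices; this part adapts the method of \cite{BH} and \cite{BHZ}. An entropy bound $o(n)$ transfers only events of exponentially small probability, and the new step is to reach all events by using invariance. The lattices attached to $x,Tx,T^2x,\ldots$ are related by Hecke correspondences, a fact also used in \cite{EFS}. Under Haar measure they come from a Markov chain with a spectral gap. If $\mu$ gave the wrong probability to one event, it would force a large deviation of this chain, and that costs entropy of order $n$.

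\section{Preliminaries}

We first fix notation and state the results that we quote. The symbols ${\mathbb P},{\mathbb E}$ refer to auxiliary random variables. Implied constants may depend on $m$ and on fixed parameters, but never on $\delta$, $b$ or $n$.

From the classical theory (Cf.\ \cite{Kh}, \cite{IK}) we use Theorems \ref{t1} and \ref{t2} for $\mu=\lambda$, the description of convergents as best approximations, and the bounds
\begin{equation}\label{cf}
q_k\geq2^{(k-1)/2},\qquad \frac1{3a_{k+1}q_k}<\|q_kx\|<\frac1{a_{k+1}q_k},\qquad k\geq1.
\end{equation}
We also use the Gauss--Kuzmin--L\'evy theorem: for some $\vartheta<1$ and all $k\geq0$,
\begin{equation}\label{mix}
\lambda(A\cap B)=\lambda(A){\rm P}(B)(1+O(\vartheta^j)),\qquad A\in\sigma(a_i:i\leq k),\ B\in\sigma(a_i:i>k+j).
\end{equation}
Since $\{a_k\}$ is exponentially $\psi$-mixing under ${\rm P}$ and $\lambda\leq2{\rm P}$, Shao's maximal inequality \cite{Sha} gives, whenever ${\rm E}[f(a_1)]=0$,
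\begin{equation}\label{max}
\int\max_{l\leq n}\Big(\sum_{k=j+1}^{j+l}f(a_k)\Big)^2d({\rm P}+\lambda)\ll n{\rm E}[f^2(a_1)],\qquad j\geq0.
\end{equation}

Let $G=SL_2({\mathbb R})$ and
\[
D_r=\begin{pmatrix}r^{1/2}&0\\0&r^{-1/2}\end{pmatrix},\quad
u_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
w=\begin{pmatrix}w_2&w_1\\w_3&-w_2\end{pmatrix},
\]
so that $D_ru_x=u_{rx}D_r$. We identify $w$ with the polynomial $P_w(x)=w_1-2w_2x-w_3x^2$, and this polynomial with its vector of coefficients in Euclidean ${\mathbb R}^3$. Then
\begin{equation}\label{ad}
{\rm Ad}(D_ru_x)w=\begin{pmatrix}-P_w'(x)/2&rP_w(x)\\w_3/r&P_w'(x)/2\end{pmatrix}.
\end{equation}
The Euclidean norm defines a right-invariant Riemannian metric on $G$, and hence a metric on $X_N=G/\Gamma_0(N)$. Let $\hm$ be the invariant probability measure on $X_N$. The space $X_1$ consists of the unimodular lattices $g{\mathbb Z}^2$. For $y\in X_N$ let $\sys(y)$ be the length of a shortest non-zero vector of the underlying lattice. The injectivity radius at $y$ is $\gg\sys(y)^2$. For $r\geq1$ the maps $D_r^{\pm1}$ are $r$-Lipschitz on $X_N$.

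Let $N_\delta(A)$ be the least number of $\delta$-balls covering $A$. The next statement is Bourgain's projection theorem \cite{Bo}, in the form of Theorem 1 in \cite{He}.

\begin{proposition}\label{bour}
For $0<\alpha<3$ and $\kappa>0$ there is $\epsilon_0\in(0,1)$ such that the following holds for all small $\delta$. Let $A$ lie in the unit ball of ${\mathbb R}^3$, with $N_\delta(A)\geq\delta^{-\alpha+\epsilon_0}$, and let $\sigma$ be a probability measure on the unit sphere. Suppose that for all $r\geq\delta$, all balls $B$ of radius $r$ and all unit vectors $w$,
\[
N_\delta(A\cap B)\leq\delta^{-\epsilon_0}r^\kappa N_\delta(A),\qquad\sigma\{e:|e\cdot w|\leq r\}\leq\delta^{-\epsilon_0}r^\kappa.
\]
Then for $e$ outside a set of $\sigma$-measure at most $\delta^{\epsilon_0}$, every $A'\subset A$ with $N_\delta(A')\geq\delta^{\epsilon_0}N_\delta(A)$ satisfies $N_\delta(e\cdot A')\geq\delta^{-\alpha/3-\epsilon_0}$.
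\end{proposition}

We need two spectral gaps. The first follows from Selberg's bound $3/16$ \cite{Se} and the decay of matrix coefficients \cite{CHH}. The second is a case of Theorem 1.1 in \cite{COU}; note that $D_m^\ell\in SL_2({\mathbb Q})$ for even $\ell$.

\begin{proposition}\label{gap}
{\rm(i)} There is $c>0$ such that, uniformly in $N$, every real Lipschitz function $F$ of mean zero on $X_N$ satisfies
\[
\Big|\int F(u_ty)F(y)\,d\hm(y)\Big|\ll|t|^{-c}(\sup|F|+\Lip F)^2.
\]
{\rm(ii)} Let $U_\ell F(g\Gamma_0(m))$ be the average of $F$ over the cosets in $g\Gamma_0(m)D_m^{-\ell}\Gamma_0(m)$. The norm of $U_\ell$ on the functions of mean zero in $L^2(X_m)$ tends to $0$ as $\ell\to\infty$ through even integers.
\end{proposition}

We fix an even $\ell$ for which this norm is at most $1/2$.

Put $\pi_x^1w=P_w(x)$ and $\pi_x^2w=(P_w(x),P_w'(x))$. For a measure $\omega$ on ${\mathbb R}^3$ let
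\[
\omega_x^d(w)=\omega\{w':|\pi_x^d(w'-w)|_\infty\leq\delta\},\qquad d=1,2.
\]

\begin{lemma}\label{proj}
Let $0<\alpha<3$ and $0<\kappa\leq1$. There is $\epsilon\in(0,1)$ such that, with $\zeta=\epsilon/50$ and $\eta=\kappa\zeta/100$, the following holds for all small $\delta$. Let $\omega$ be a probability measure on a ball of radius $1$, and let $\sigma$ be a probability measure on $[0,1]$ with
\begin{equation}\label{fr}
\sigma(I)\leq\delta^{-\eta}|I|^\kappa\quad\text{for all intervals $I$ with }|I|\geq\delta.
\end{equation}
{\rm(a)} If all $\delta$-balls have $\omega$-mass at most $B$, then $\omega_x^d(w)\leq\delta^{-\zeta}B^{d/3}$ for $d=1,2$, outside a set of $\sigma\otimes\omega$-measure $O(\delta^{\kappa\zeta/60})$.

\noindent{\rm(b)} If all $r$-balls, $\delta\leq r\leq1$, have $\omega$-mass at most $\delta^{-\epsilon}r^\alpha$, then $\omega_x^1(w)\leq\delta^{\alpha/3+\epsilon}$ outside a set of $\sigma\otimes\omega$-measure at most $\delta^\epsilon$.
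\end{lemma}

\begin{proofof}{Lemma \ref{proj}}
Take $\epsilon=\epsilon_0/5$, where $\epsilon_0$ is given by Proposition \ref{bour} for the parameters $\alpha$ and $\min\{\alpha,\kappa/2\}$. For a threshold $v>0$ let $H_x=\{w:\omega_x^d(w)>v\}$. The set $\pi_x^dH_x$ is covered by $O(1/v)$ cubes of side $\delta$.

(a) Let $v=\delta^{-\zeta}B^{d/3}$ and $\rho=\delta^{\zeta/10}$, and suppose that $x,x',x''$ are $\rho$-separated. We claim that $H_x\cap H_{x'}\cap H_{x''}$ is covered by $O(v^{-3/d})$ sets of diameter $O(\rho^{-3}\delta)$. For $d=1$ this follows from Lagrange interpolation. For $d=2$, the kernels of the three projections are spanned by $(X-x)^2$, $(X-x')^2$ and $(X-x'')^2$, which form a basis of determinant $\gg\rho^3$ in absolute value. Knowing one projection up to $\delta$ determines the other two coordinates in this basis up to $O(\rho^{-3}\delta)$. The claim then follows from the Loomis--Whitney inequality.

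The intersection therefore has mass $\ll\rho^{-9}v^{-3/d}B\leq\delta^{\zeta/2}$. By (\ref{fr}), the triples that are not $\rho$-separated have $\sigma^{\otimes3}$-measure $\ll\delta^{-\eta}\rho^\kappa\leq\delta^{\kappa\zeta/20}$. Hence $\int\sigma\{x:w\in H_x\}^3d\omega(w)\ll\delta^{\kappa\zeta/20}$, and Jensen's inequality gives (a).

(b) Let $v=\delta^{\alpha/3+\epsilon}$. Discard the cubes of the $\delta$-grid whose mass is below $\delta^4$. Sort the others into $O(\ln(1/\delta))$ classes, within which masses differ by a factor at most $2$, and discard the classes of total mass below $\delta^{2\epsilon}$. For a remaining class, let $A$ contain one point of the support of $\omega$ from each cube. Then
\[
N_\delta(A)\asymp|A|\gg\delta^{-\alpha+3\epsilon},\qquad |A\cap B(w,r)|\ll\delta^{-3\epsilon}r^\alpha|A|\quad(r\geq\delta).
\]
For a unit vector $w$, the set $\{x\in[0,1]:|P_w(x)|\leq2r\}$ lies in two intervals of length $O(r^{1/2})$. So Proposition \ref{bour} applies to $A$ and the directions of $(1,x,x^2)$. The points of $A$ whose cubes meet $H_x$ have a projection with covering number $O(\delta^{-\alpha/3-\epsilon})$. Thus they form a proportion $O(\delta^{\epsilon_0})$ of $A$, except for $x$ in a set of measure at most $\delta^{\epsilon_0}$. In total the exceptional measure is $O(\delta^{2\epsilon}\ln(1/\delta))$.
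\end{proofof}

The following lemma is a version of the multislicing estimate of B\'enard and He \cite{BH}.

\begin{lemma}\label{grow}
Let $\alpha,\kappa,\eta,\sigma$ be as in Lemma \ref{proj} and let $\delta$ be small. Let $\nu$ be a measure of mass at most $1$ on $\{\sys\geq\delta^{1/2}\}\subset X_1$ such that $\nu(B(y,r))\leq\delta^{-\eta}r^\alpha$ for all $y$ and $\delta^4\leq r\leq\delta^2$. If $E$ is a union of at most $\delta^{-3\alpha-\eta}$ balls of radius $\delta^3$, then
\[
\sigma\otimes\nu\{(x,y):D_{1/\delta}u_xy\in E\}\leq\delta^\eta.
\]
\end{lemma}

\begin{proofof}{Lemma \ref{grow}}
Choose a maximal $\delta^2/4$-separated set of points $y_Q$ in $\{\sys\geq\delta^{1/2}\}$. Partition this region into Borel pieces $Q$, each within distance $\delta^2/4$ of $y_Q$. On $Q$ use the coordinate $w$ given by $y=\exp(w)y_Q$, $|w|\leq\delta^2/2$. The grid of mesh $\delta^3$ cuts the pieces into $O(\delta^{-9})$ sets, which we call cubes. Those of mass below $\delta^{10}$ have total mass $O(\delta)$. The others fall into $O(\ln(1/\delta))$ dyadic classes. We restrict $\nu$ to one class, so that each cube has mass $0$ or a mass in $[M,2M]$, where $M\ll\delta^{3\alpha-\eta}$.

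Fix $x$. For $y\in Q$ define the following subsets of $Q$:
\begin{itemize}
\item ${\cal C}(y)$ is the cube containing $y$;
\item the tube ${\cal T}(y)$ is the union of the cubes whose centres are sent by $\pi_x^2$ to the same cell of the $\delta^3$-grid as the centre of ${\cal C}(y)$;
\item the box ${\cal B}(y)$ consists of the points of ${\cal T}(y)$ sent by $\pi_x^1$ to the same cell of the $\delta^4$-grid as $y$.
\end{itemize}

The preimage of a $\delta^3$-ball under $D_{1/\delta}u_x$ meets $O(1)$ boxes. Indeed, by (\ref{ad}) any two of its points satisfy $y'=\exp(v)y$ with $|v|\ll\delta^2$, $|P_v'(x)|\ll\delta^3$ and $|P_v(x)|\ll\delta^4$. So the preimage meets $O(1)$ pieces, and within one piece the coordinates satisfy $w'-w=v+O(\delta^4)$.

Each tube is partitioned by its cubes and also by its boxes. Therefore
\[
\int\frac{\nu({\cal B}(y))\,\nu({\cal C}(y))}{\nu({\cal T}(y))\,\nu({\cal B}(y)\cap{\cal C}(y))}\,d\nu(y)\leq\sum_{\cal T}\sum_{{\cal B},{\cal C}\subset{\cal T}}\frac{\nu({\cal B})\nu({\cal C})}{\nu({\cal T})}\leq1.
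\]
Outside a set of measure $\delta^\zeta$ we thus have
\[
\nu({\cal B}(y))\leq\delta^{-\zeta}\nu({\cal T}(y))R(y),\qquad R(y)=\frac{\nu({\cal B}(y)\cap{\cal C}(y))}{\nu({\cal C}(y))}.
\]

The next estimates hold outside a set of $\sigma\otimes\nu$-measure $O(\delta^{\kappa\zeta/60})$. In each piece move the mass of every cube to its centre, normalize, and dilate by $\delta^{-2}$. Lemma \ref{proj}(a) with $d=2$ gives
\[
\nu({\cal T}(y))\ll\delta^{-\zeta}M^{2/3}\nu(Q)^{1/3}\leq\delta^{-\zeta}M^{2/3}\delta^{(2\alpha-\eta)/3}.
\]
To bound $R$, normalize $\nu$ on each cube and dilate by $\delta^{-3}$. If $M\leq\delta^{3\alpha+\epsilon/2}$, then Lemma \ref{proj}(a) with $d=1$ gives $R(y)\ll\delta^{-\zeta}(\delta^{4\alpha-\eta}/M)^{1/3}$, and so $\nu({\cal B}(y))\ll\delta^{3\alpha+\epsilon/6-4\zeta}$. If $M>\delta^{3\alpha+\epsilon/2}$, then Lemma \ref{proj}(b) applies and gives $R(y)\leq\delta^{\alpha/3+\epsilon}$, and so $\nu({\cal B}(y))\ll\delta^{3\alpha+\epsilon-3\zeta}$.

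In both cases $\nu({\cal B}(y))\leq\delta^{3\alpha+\epsilon/12}$. The preimage of $E$ meets $O(\delta^{-3\alpha-\eta})$ boxes. Summing over the classes, we bound the measure in the lemma by $O((\delta^{\kappa\zeta/60}+\delta^{\epsilon/12-\eta})\ln(1/\delta))$, which is at most $\delta^\eta$ for small $\delta$.
\end{proofof}

Let $b$ be a large integer and $0<\kappa\leq1$. A {\em $(b,\kappa)$-walk} on $X_N$ is a sequence $z_k=u_{\xi_k}D_bz_{k-1}$. Here $z_0$ is not random, and the $\xi_k$ are independent, take values in $\{0,\ldots,b-1\}$, and take each value with probability at most $b^{-\kappa}$. We have
\begin{equation}\label{walk}
z_{k+j}=D_b^ju_xz_k,\qquad x=\sum_{i=1}^j\xi_{k+i}b^{-i},\qquad{\mathbb P}[x\in I]\leq2b|I|^\kappa\quad\text{if }|I|\geq b^{-j}.
\end{equation}
Put $\gamma=\kappa/4$. The next lemma uses the contraction argument of Eskin and Margulis \cite{EM}.

\begin{lemma}\label{height}
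If $b$ is large in terms of $\kappa$ and $\sys(z_0)\geq1/b$, then ${\mathbb P}[\sys(z_k)<b^{-A}]\leq b^{-\gamma(A-4)}$ for all $k$ and $A$.
\end{lemma}

\begin{proofof}{Lemma \ref{height}}
Use (\ref{walk}) with $j=4$. For a unit vector $v$ we always have $|D_b^4u_xv|\geq b^{-2}/2$. Moreover $|D_b^4u_xv|\geq b$ unless $|v_1+xv_2|<1/b$, and this has probability $O(b^{-\kappa})$. Hence ${\mathbb E}|D_b^4u_xv|^{-\gamma}\leq1/2$. All vectors of length below $1$ in a unimodular lattice are parallel. It follows that $M_k={\mathbb E}[\sys(z_k)^{-\gamma}]$ satisfies $M_{k+4}\leq M_k/2+2b^{2\gamma}$. Since $M_k\leq2b^{5\gamma/2}$ for $k\leq3$, we get $M_k\leq b^{4\gamma}$ for all $k$. Now apply Markov's inequality.
\end{proofof}

For a fixed walk with identically distributed steps on a fixed space, exponential equidistribution is proved in \cite{BHZ}. We need uniformity in $b$, in the laws of the steps and in the level $N$. We therefore give a proof, which follows the strategy of that paper.

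\begin{proposition}\label{equi}
For $0<\kappa\leq1$ and $A\geq1$ there is $L$ such that the following holds for all large $b$. If $N\leq b$ and $\{z_k\}$ is a $(b,\kappa)$-walk on $X_N$ with $\sys(z_0)\geq b^{-A}$, then
\[
\Big|{\mathbb E}F(z_k)-\int F\,d\hm\Big|\leq b^{-A}\qquad\text{whenever }k\geq L,\ |F|\leq1,\ \Lip F\leq b^A.
\]
\end{proposition}

\begin{proofof}{Proposition \ref{equi}}
Call $\alpha$ {\em attained} if for every sufficiently large integer $s$ there are $k_s$ and $\epsilon_s>0$ with the following property. For all large $b$, all $(b,\kappa)$-walks on $X_1$ with $\sys(z_0)\geq1/b$, all $k\geq k_s$, and every union $E$ of at most $b^{\alpha s}$ balls of radius $b^{-s}$, we have ${\mathbb P}[z_k\in E]\leq b^{-\epsilon_s}$. By Lemma \ref{height}, for such walks ${\mathbb P}[\sys(z_k)<b^{-5}]\leq b^{-\gamma}$.

{\em Step 1: $\kappa/4$ is attained.} Let $j=\lfloor s/2\rfloor$ and condition on $z=z_{k-j}$ with $\sys(z)\geq b^{-5}$. The preimage of a $b^{-s}$-ball under $D_b^j$ has diameter at most $2b^{-j}$. The map $x\mapsto u_xz$ is uniformly bi-Lipschitz on intervals whose length is a small multiple of $b^{-10}$. By (\ref{walk}) each ball thus has conditional probability $O(b^{11-\kappa j})$. For large $s$, a union of $b^{\kappa s/4}$ balls has conditional probability at most $1/b$.

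{\em Step 2: every $\alpha<3$ is attained.} Suppose that the supremum $\alpha$ of the attained numbers is below $3$. Take $\eta$ from Lemma \ref{proj} and put $\alpha'=\alpha-\eta/8$. Let $j$ be a large fixed integer, $\delta=b^{-j}$, and let $k$ be large.

For $2j-1\leq s\leq4j$ consider the points $y$ with ${\mathbb P}[z_{k-j}\in B(y,b^{-s}/2)]>b^{-\alpha's}$. They are covered by at most $b^{\alpha's}$ balls of radius $b^{-s}$. Remove all these points, and the set $\{\sys<b^{-5}\}$, from the law of $z_{k-j}$, and call the remaining measure $\nu$. Since $\alpha'$ is attained, the removed mass is at most a fixed negative power of $b$. For $\delta^4\leq r\leq\delta^2$, choosing $s$ with $4r\leq b^{-s}<4br$ shows that
\[
\nu(B(y,r))\leq(4br)^{\alpha'}\leq\delta^{-\eta}r^\alpha.
\]
Condition (\ref{fr}) holds by (\ref{walk}). By Lemma \ref{grow}, the probability that $z_k$ lies in a given union of $b^{(3\alpha+\eta)j}$ balls of radius $b^{-3j}$ is at most a fixed negative power of $b$. Taking $j=\lfloor s/3\rfloor$ we see that $\alpha+\eta/4$ is attained, a contradiction.

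{\em Step 3: a small power saving.} Let $\sys(z_0)\geq1/b$, $|F|\leq2$, $\Lip F\leq b$ and $\int F\,d\hm=0$. For a large fixed $j$ put $\Phi(z)={\mathbb E}F(D_b^ju_xz)$, with $x$ formed from the last $j$ steps, so that ${\mathbb E}F(z_k)={\mathbb E}\Phi(z_{k-j})$. If $x'$ is an independent copy of $x$, then Proposition \ref{gap}(i) gives
\[
\int\Phi^2d\hm={\mathbb E}\int F(u_{b^j(x-x')}y)F(y)\,d\hm(y)\ll{\mathbb P}[|x-x'|\leq b^{-j/2}]+b^{2-cj/2}\ll b^{-2c'j},
\]
where $c'=\min\{c,\kappa\}/5$. Also $\Lip\Phi\ll b^{j+1}$.

Put $s=j+3$ and $E=\{|\Phi|>1/b,\ \sys\geq b^{-5}\}$. A ball of radius $b^{-s}/2$ centred in $E$ has measure $\gg b^{-3s-2}$, because $\Gamma_0(N)$ has index at most $b^2$ in $SL_2({\mathbb Z})$. On this ball $|\Phi|>1/(2b)$. Hence $E$ is covered by $O(b^{3s+4-2c'j})\leq b^{(3-c')s}$ balls of radius $b^{-s}$, and so is its image in $X_1$. Step 2 now gives $|{\mathbb E}F(z_k)|\leq b^{-\epsilon}$ for $k\geq k'$, where $\epsilon\in(0,1)$ and $k'$ depend only on $\kappa$.

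{\em Step 4: any power saving.} Take an integer $e>2A/\epsilon$. Condition on the first $k\bmod e$ steps; after them $\sys\geq b^{-e}$. Grouped $e$ at a time, the remaining steps form a $(b^e,\kappa)$-walk. Step 3 for this walk proves the proposition with $L=e(k'+1)$.
\end{proofof}

The next inequality is a Chernoff bound of a familiar type (Cf.\ \cite{Le}).

\begin{lemma}\label{chern}
Let $\{Y_j\}$ be a stationary Markov chain with marginal law $\pi$, whose transition operator $U$ has norm at most $1/2$ on the functions of mean zero in $L^2(\pi)$. Suppose that $|f_j|\leq1$, $\pi(f_j)=0$ and $\pi(f_j^2)\leq p$. Then
\[
{\mathbb E}\exp\Big(\theta\sum_{j=0}^{J-1}f_j(Y_j)\Big)\leq e^{7\theta^2pJ},\qquad|\theta|\leq1/4.
\]
\end{lemma}

\begin{proofof}{Lemma \ref{chern}}
Put $v=|\theta|\sqrt p$. Then $\pi(e^{\theta f_j})\leq1+v^2$, $\|e^{\theta f_j}-1\|_2\leq2v$ and $e^{\theta f_j}\leq4/3$. For $g\in L^2(\pi)$ write $g^0=g-\pi(g)$. If $\tilde g=U(e^{\theta f_j}g)$, then
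\[
|\pi(\tilde g)|\leq(1+v^2)|\pi(g)|+2v\|g^0\|_2,\qquad\|\tilde g^0\|_2\leq v|\pi(g)|+\tfrac23\|g^0\|_2.
\]
So passing from $g$ to $\tilde g$ multiplies $|\pi(g)|+6v\|g^0\|_2$ by at most $1+7v^2$. Apply this $J$ times, starting from $g=1$.
\end{proofof}

We return to continued fractions. For an integer $t\geq0$ let $V_t(x)$ be the word, possibly empty, formed by the $a_{k+1}(x)$ with $m^t\leq q_k(x)^2<m^{t+1}$. The concatenation $V_0V_1V_2\cdots$ is the whole sequence of partial quotients.

These words can be read from lattices. Call a vector $v$ of $y\in X_1$ {\em minimal} if $v_2>0$ and $0,\pm v$ are the only $w\in y$ with $|w_1|\leq|v_1|$ and $|w_2|\leq v_2$. Give it the label $\lfloor v_2^+/v_2\rfloor$, where $v_2^+$ is the least positive second coordinate of a vector $v^+\in y$ with $|v_1^+|<|v_1|$. If there is no such vector, the label is $0$. Let $V(y)$ list the labels of the minimal vectors with $1\leq v_2<\sqrt m$, in order of increasing $v_2$.

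Minimality and labels are preserved by $D_r$. The minimal vectors of $u_x{\mathbb Z}^2$ with $v_2>1$ are the best approximation vectors, with $v_2=q_k$ and label $a_{k+1}$. Since $u_{T^jx}{\mathbb Z}^2=D_m^ju_xD_m^{-j}{\mathbb Z}^2$, we obtain
\begin{equation}\label{dani}
V_t(T^jx)=V(D_m^{t+j}u_xD_m^{-j}{\mathbb Z}^2),\qquad t\geq1,\ j\geq0.
\end{equation}

\begin{lemma}\label{stab}
The set of $y\in X_1$ for which $V$ is not constant on $B(y,r)$ has measure $O(r^{1/3})$.
\end{lemma}

\begin{proofof}{Lemma \ref{stab}}
Let $R$ be large. By Siegel's mean value formula, all $y$ outside a set of measure $O(1/R)$ have two properties. First, no non-zero $w\in y$ has $|w_1|\leq1/R$ and $|w_2|\leq\sqrt m$. Second, no non-zero $w\in y$ with $|w|\leq10R$ has a coordinate within $R^{-2}$ of $0$, $1$ or $\sqrt m$.

For such $y$, Minkowski's theorem shows that a minimal vector with $1\leq v_2<\sqrt m$ has $|v_1|\leq1$ and $v_2^+\leq1/|v_1|\leq R$. Comparing the sizes of the coordinates of $v$ and $w$ amounts to finding the signs of the coordinates of $v\pm w$. The label is found from the signs of $v_2^+-iv_2$, $i\leq R+1$. So $V(y)$ is determined by the signs of $w_1$, $w_2$, $w_2-1$ and $w_2-\sqrt m$ for $w\in y$ with $|w|\leq5R$. These signs, and hence $V$, do not change when $y$ moves by less than a small multiple of $R^{-3}$.
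\end{proofof}

From now on $\kappa$ is fixed with $0<\kappa\leq h/(3\ln m)$. The same $\kappa$ is admissible for $\lambda$, so every statement below applies to $\lambda$ as well. Let $\mu_n$ be the law of $(x_1,\ldots,x_n)$ and $H_n$ its entropy; recall that $H_n/n$ decreases to $h$. Call a block of $n$ digits {\em light} if its $\mu_n$-mass is at most $m^{-2\kappa n}$. Let $G_{n,K}$ be the set of $x$ for which every block of $n$ consecutive digits among the first $Kn$ is light.

\begin{lemma}\label{light}
{\rm(i)} For each $K$, $\mu$-almost every $x$ lies in $G_{n,K}$ for all large $n$.

\noindent{\rm(ii)} Let $B=\lceil3/\kappa^2\rceil$. For $\mu$-almost every $x$ and all large $t$, the words $V_0,\ldots,V_{t-1}$ are constant on the $m$-adic interval of length $m^{-Bt}$ containing $x$.
\end{lemma}

\begin{proofof}{Lemma \ref{light}}
(i) We argue as in the Shannon--McMillan--Breiman theorem. The functions $I_k=-\ln\mu[x_1\,|\,x_2,\ldots,x_k]\geq0$ converge almost everywhere to a function with integral $h$. So for large $r$ the function $I=\min\{r,\inf_{k\geq r}I_k\}$ has integral above $2h/3$. We have
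\[
-\ln\mu_n(x_{j+1},\ldots,x_{j+n})=\sum_{i=0}^{n-1}I_{n-i}(T^{j+i}x)\geq\sum_{i=0}^{n-r}I(T^{j+i}x).
\]
By the ergodic theorem the last sum is almost surely $n\int I\,d\mu+o(n)$, uniformly in $j\leq Kn$.

(ii) For $q\geq2$ let $n=\lceil(2/\kappa)\log_mq\rceil$. There are $O(q)$ $m$-adic intervals of length $m^{-n}$ within distance $m^{-n}$ of a fraction with denominator $q$. The light ones have total mass $O(q^{-3})$. By (i) and the Borel--Cantelli lemma, almost every $x$ satisfies $|x-p/q|\gg_xq^{-2/\kappa}$ for all $p,q$. In particular $q_{k+1}\ll_xq_k^{2/\kappa}$.

Let $k$ be the last index with $q_k^2<m^t$. The interval around $x$ on which $a_1,\ldots,a_{k+1}$ are constant has rational endpoints with denominators at most $2q_{k+1}$. Their distance from $x$ is $\gg_xq_k^{-4/\kappa^2}\geq m^{-2t/\kappa^2}$. This gives (ii).
\end{proofof}

We can now state the main estimate. Let $L$ be the integer given by Proposition \ref{equi} for $A=40/\gamma$. Consider integers
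\begin{equation}\label{times}
t_1\geq Ln,\qquad t_{i+1}\geq t_i+Ln\quad(1\leq i<r),\qquad t_r\leq Kn,
\end{equation}
and put $W(x)=(V_{t_i+t}(x))_{1\leq i\leq r,\,0\leq t\leq n}$. For a set $S$ of such arrays let $p(S)$ be the probability that $(V(D_m^ty_i))_{i,t}\in S$, where $y_1,\ldots,y_r\in X_1$ are independent with law $\hm$. Note that $p(S)$ does not depend on $\mu$.

\begin{proposition}\label{main}
Fix an integer $K$, and put $K'=K+19$, $G_n=G_{n,K'}$ and
\[
\varepsilon_n=\frac{K'H_n-H_{K'n}+\ln3}{\lfloor n/\ell\rfloor}\ll\frac{H_n}n-\frac{H_{K'n}}{K'n}+\frac1n.
\]
For all large $n$, all times satisfying {\rm(\ref{times})}, all sets $S$, all $0<\theta\leq1/4$ and all events $C$ depending only on $x_1,\ldots,x_n$,
\begin{align}
\mu(G_n\cap[W\in S])&\leq(1+7\theta)p(S)+\varepsilon_n/\theta,\label{up}\\
\mu(C\cap[W\in S])&\geq(\mu(C)-\mu(G_n^c)-7\theta)p(S)-\varepsilon_n/\theta.\label{low}
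\end{align}
\end{proposition}

\begin{proofof}{Proposition \ref{main}}
Put $b=m^n$, $J=\lfloor n/\ell\rfloor$ and $p=p(S)$. For $y=g\Gamma_0(b)\in X_b$ define the array
\[
\Omega(y)=\big(V(D_m^{t+j}gD_m^{-j}{\mathbb Z}^2)\big)_{0\leq t\leq n,\ 0\leq j<n}.
\]
This is well defined, because $\Gamma_0(b)$ preserves $D_m^{-j}{\mathbb Z}^2=m^{-j/2}({\mathbb Z}\times m^j{\mathbb Z})$. Let $\Omega_i(x)=\Omega(D_m^{t_i}u_x\Gamma_0(b))$. By (\ref{dani}), the entries with index $j$ of $\Omega_1(x),\ldots,\Omega_r(x)$ form the array $W(T^jx)$.

{\em Step 1: independent blocks.} Let $\xi_1,\xi_2,\ldots$ be the digits of $x$ in base $b$. Define a measure ${\mathbb P}$ under which they are independent, $\xi_1$ has law $\mu_n$, and every other $\xi_k$ has the law $\mu_n$ conditioned on being light. For large $n$ the light blocks have total mass at least $1/2$, so these conditioned laws have atoms at most $b^{-\kappa}$. Let $z_0=\Gamma_0(b)$ and $z_k=u_{\xi_k}D_bz_{k-1}$. Given $\xi_1,\xi_2$, the sequence $z_2,z_3,\ldots$ is a $(b,\kappa)$-walk on $X_b$ with $\sys(z_2)\geq1/b$.

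Put $l_0=2$ and $l_i=\lfloor t_i/n\rfloor+19\leq K'$. Let $\Omega_i^\circ$ be the value of $\Omega_i$ if $\Omega_i$ is constant on the interval determined by $\xi_1,\ldots,\xi_{l_i}$, and a new symbol $*$ otherwise. We claim that, given $\xi_1,\xi_2$, the ${\mathbb P}$-law of $(\Omega_1^\circ,\ldots,\Omega_r^\circ)$ is within $1/b$ in total variation of the law of $r$ independent copies of $\Omega$ under $\hm$.

Let $\varrho(y)$ be the distance from $y$ to $\{y':\Omega(y')\neq\Omega(y)\}$. Each map $g\Gamma_0(b)\mapsto D_m^{t+j}gD_m^{-j}{\mathbb Z}^2$ preserves measure and is $b^2$-Lipschitz. So Lemma \ref{stab} gives $\hm[\varrho<2b^{-17}]\ll n^2b^{-5}$. For any set $\Sigma$ of arrays, the function
\[
F(y)=I_{[\Omega(y)\in\Sigma]}\min\{1,(b^{17}\varrho(y)-1)_+\}
\]
is $b^{17}$-Lipschitz, and its integral is at least $\hm[\Omega\in\Sigma]-O(n^2b^{-5})$.

If $x$ has the digits $\xi_1,\ldots,\xi_{l_i}$, then $D_m^{t_i}u_x\Gamma_0(b)$ is within $b^{-18}$ of $D_m^{t_i-nl_i}z_{l_i}$. Hence
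\[
I_{[\Omega_i^\circ\in\Sigma]}\geq F(D_m^{t_i-nl_i}z_{l_i}),
\]
and the right side is a $b^{36}$-Lipschitz function of $z_{l_i}$. Now $l_i-l_{i-1}\geq L$. By Proposition \ref{equi},
\[
{\mathbb P}[\Omega_i^\circ\in\Sigma\,|\,\xi_1,\ldots,\xi_{l_{i-1}}]\geq\hm[\Omega\in\Sigma]-b^{-4}\qquad\text{for all }\Sigma,
\]
provided that $\sys(z_{l_{i-1}})\geq b^{-A}$. By Lemma \ref{height} this proviso fails with probability at most $b^{-4}$. The variables $\Omega_1^\circ,\ldots,\Omega_{i-1}^\circ$ are functions of $\xi_1,\ldots,\xi_{l_{i-1}}$. Induction on $i$ bounds the total variation distance by $2Kb^{-4}$, which proves the claim.

{\em Step 2: the Hecke chain.} A point $g\Gamma_0(b)$ is the same thing as a lattice $\Lambda_0=g{\mathbb Z}^2$ together with a sublattice $\Lambda_n$ such that $\Lambda_0/\Lambda_n$ is cyclic of order $m^n$. The intermediate lattices of index $m^j$ are $\Lambda_j=g({\mathbb Z}\times m^j{\mathbb Z})$. Under $\hm$, given $\Lambda_0,\ldots,\Lambda_j$ with $j\geq1$, the lattice $\Lambda_{j+1}$ is uniform among the $m$ sublattices $\Lambda\subset\Lambda_j$ for which $\Lambda_{j-1}/\Lambda$ is cyclic of order $m^2$. The rescaled pairs
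\[
m^{-j/2}(\Lambda_j,\Lambda_{j+1})=gD_m^{-j}\Gamma_0(m)\in X_m,\qquad0\leq j<n,
\]
therefore form a stationary Markov chain. Its $\ell$-step transition operator is $U_\ell$. For $r$ independent copies the operator is $U_\ell^{\otimes r}$, which again has norm at most $1/2$ on functions of mean zero. The event that the entries with index $j$ of the $r$ copies of $\Omega$ form an array in $S$ depends only on the state of this chain at time $j$. It has probability $p$, since $\hm$ is $D_m$-invariant.

For $|\theta|\leq1/4$ put
\[
\Phi(x)=\exp\Big(\theta\sum_{j=0}^{J-1}I_C(T^{j\ell}x)\big(I_{[W(T^{j\ell}x)\in S]}-p\big)\Big)\leq b.
\]
The factors $I_C(T^{j\ell}x)$ depend only on $\xi_1,\xi_2$, so $\Phi$ is a function of $\xi_1,\xi_2,\Omega_1,\ldots,\Omega_r$. Let $\Phi^\circ$ be the same function of $\xi_1,\xi_2,\Omega_1^\circ,\ldots,\Omega_r^\circ$, with the value $b$ if some $\Omega_i^\circ$ equals $*$. Then $\Phi\leq\Phi^\circ$, and $\Phi^\circ$ depends only on $\xi_1,\ldots,\xi_{K'}$. Conditioning on $\xi_1,\xi_2$ and using Step 1 and Lemma \ref{chern}, we get
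\[
{\mathbb E}\Phi^\circ\leq e^{7\theta^2pJ}+1.
\]

{\em Step 3: entropy and invariance.} Let $G'$ be the event that $\xi_2,\ldots,\xi_{K'}$ are light. On $G'$ we have $\mu_n^{\otimes K'}\leq{\mathbb P}$. By stationarity, the relative entropy of $\mu_{K'n}$ with respect to $\mu_n^{\otimes K'}$ is $K'H_n-H_{K'n}$. The variational inequality for relative entropy, applied to $I_{G'}\ln\Phi^\circ$, gives
\begin{equation}\label{ent}
\int_{G'}\ln\Phi\,d\mu\leq K'H_n-H_{K'n}+\ln(1+{\mathbb E}\Phi^\circ)\leq J(7\theta^2p+\varepsilon_n).
\end{equation}
If $T^{j\ell}x\in G_n$ for some $0\leq j<J$, then $x\in G'$. So by invariance
\[
\mu(G_n\cap[W\in S])\leq\int_{G'}\frac1J\sum_{j=0}^{J-1}I_{[W(T^{j\ell}x)\in S]}\,d\mu.
\]
Together with (\ref{ent}) for $C=[0,1)$ and $\theta>0$, this proves (\ref{up}). Invariance also gives
\[
\int_{G'}I_C(T^{j\ell}x)\big(p-I_{[W(T^{j\ell}x)\in S]}\big)\,d\mu\geq(\mu(C)-\mu(G_n^c))p-\mu(C\cap[W\in S]).
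\]
Together with (\ref{ent}) for $-\theta$, this proves (\ref{low}).
\end{proofof}

We shall use Proposition \ref{main} through two lemmas that compare $\mu$ with $\lambda$.

\begin{lemma}\label{tv}
For every $k\in{\mathbb N}$ and $\epsilon>0$ there is $\eta>0$ with the following property. Let ${\cal I}\subset[\epsilon\tau,\tau]$ be a union of $k$ intervals of length at most $\eta\tau$. Then the total variation distance between the laws of $(V_t)_{t\in{\cal I}}$ under $\mu$ and under $\lambda$ tends to $0$ as $\tau\to\infty$, uniformly in ${\cal I}$.
\end{lemma}

\begin{proofof}{Lemma \ref{tv}}
We may assume that the left endpoints are integers. Put $e_s=\lceil\eta\tau\rceil(kL)^s$. For some $0\leq s<k$, none of the $k-1$ gaps between consecutive left endpoints lies in $(e_s,e_{s+1}]$. Join the intervals whose left endpoints are separated by gaps at most $e_s$. This covers ${\cal I}$ by intervals $[t_i,t_i+n]$ with $n=ke_s$ and $t_{i+1}-t_i\geq Ln$. If $\eta$ is small and $\tau$ is large, (\ref{times}) holds with $K=\lceil1/\eta\rceil$.

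Since $\varepsilon_n\to0$ and $\mu(G_n)\to1$, (\ref{up}) gives $\mu[W\in S]\leq p(S)+o(1)$ uniformly in $S$. So the law of $W$ under $\mu$ approaches $p$ in total variation. The same is true under $\lambda$.
\end{proofof}

Fix an integer $M\geq L$. Let $\tau_0=M$, $n_i=\lfloor\tau_i/M\rfloor$ and $\tau_{i+1}=\tau_i+n_i$, so that $\tau_{i+1}/\tau_i\to1+1/M$. Put ${\cal W}_i=\sigma(V_t:\tau_i\leq t<\tau_{i+1})$.

\begin{lemma}\label{bc}
There are numbers $\delta_i\geq0$ with $\sum\delta_i<\infty$ and sets $O_i$ with $\mu(\liminf O_i)=1$ such that, for any events $E_i\in{\cal W}_i$,
\begin{equation}\label{dom}
\mu(E_i\cap O_i)\leq6\lambda(E_i)+\delta_i.
\end{equation}
Moreover $\mu(\limsup E_i)=\lambda(\limsup E_i)$.
\end{lemma}

\begin{proofof}{Lemma \ref{bc}}
Apply Proposition \ref{main} with $r=1$, $t_1=\tau_i$, $n=n_i$ and $K=2M$. Write $E_i=[W\in S_i]$, $p_i=p(S_i)$ and $O_i=G_{n_i}$. There is $d$ with $n_{i+d}\geq K'n_i$ for large $i$, and $H_n/n$ is non-increasing. By telescoping,
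\[
\sum_i\varepsilon_{n_i}<\infty.
\]
Now (\ref{dom}) follows from (\ref{up}) for $\mu$ with $\theta=1/4$ and (\ref{low}) for $\lambda$ with $\theta=1/14$; under $\lambda$ all blocks are light.

For the last assertion it is enough to show that $\mu(\limsup E_i)$ is $0$ or $1$ according as $\sum p_i$ converges or diverges, since this applies to $\lambda$ too. The convergent case follows from (\ref{up}) and the Borel--Cantelli lemma.

Suppose that $\sum p_i=\infty$. Let $E_i'$ be the union of the $m$-adic intervals of length $m^{-B\tau_{i+1}}$ that meet $E_i$. By Lemma \ref{light}(ii), $\limsup E_i'=\limsup E_i$ almost surely. Enlarge $d$ so that $n_{i+d}\geq B\tau_{i+1}$ for large $i$. Restrict all indices to a residue class modulo $d$ along which $\sum p_i$ diverges.

For a large $i_0$ let $C_i$ be the complement of $\bigcup_{i_0\leq j<i}E_j'$. It depends only on the first $n_i$ digits, and the sets $C_i\cap E_i$, $i\geq i_0$, are disjoint. If $v=\inf_i\mu(C_i)$ were positive, (\ref{low}) with $\theta=v/28$ would give
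\[
\mu(C_i\cap E_i)\geq vp_i/2-28\varepsilon_{n_i}/v
\]
for large $i$. This is impossible, because the right side has an infinite sum. Hence $\mu(\bigcup_{j\geq i_0}E_j')=1$ for all large $i_0$, as required.
\end{proofof}

\section{Proofs}

Let $k(t)$ be the number of partial quotients in the words $V_s$ with $s<t$, and put $\beta=6\pi^{-2}\ln2\ln m$. The relation $n^{-1}\ln q_n\to\pi^2/(12\ln2)$ is equivalent to $k(t)\sim\beta t$.

\begin{proofof}{Theorem \ref{t1}}
We may assume $f\geq0$. Let $F$ be either $f$, with $r=1$, or the indicator of a word of length $r$. Put $\bar F={\rm E}[F(a_1,\ldots,a_r)]$. Let $F_i$ be the sum of $F$ over all subwords of length $r$ of $V_{\tau_i}\cdots V_{\tau_{i+1}-1}$.

The theorem is known for $\lambda$, so $F_i/n_i\to\beta\bar F$ holds $\lambda$-almost everywhere. By Lemma \ref{bc}, applied to the events $[\,|F_i/n_i-\beta\bar F|>\epsilon]$, it holds $\mu$-almost everywhere too. For $r>1$, only $O(i)$ subwords cross one of the boundaries $\tau_0,\ldots,\tau_i$. Hence, $\mu$-almost everywhere,
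\[
\frac1{\tau_i}\sum_{k\leq k(\tau_i)}F(a_k,\ldots,a_{k+r-1})\to\beta\bar F,\qquad\frac{k(\tau_i)}{\tau_i}\to\beta,
\]
the second relation being the case $f=1$. The sums and $k(t)$ are non-decreasing, and $\tau_{i+1}/\tau_i\to1+1/M$. Since $M$ can be taken arbitrarily large, the theorem follows.
\end{proofof}

\begin{proofof}{Theorem \ref{t2}}
Let ${\cal A}(\psi)$ be the set in the theorem. Let ${\cal B}(\psi)$ be the set of $x$ such that, for infinitely many $t$, the word $V_t(x)$ has an entry larger than $1/(3m^{(t+1)/2}\psi(m^{t/2}))$. By Lemma \ref{bc}, $\mu({\cal B}(\psi))=\lambda({\cal B}(\psi))$. Put
\[
\psi^+(y)=3\sqrt m\,\psi(y/\sqrt m),\qquad\psi^-(y)=\psi(\sqrt m\,y)/(3\sqrt m),
\]
so that $(\psi^-)^+=\psi$. Since $\psi$ is non-increasing and convergents are best approximations, $x\in{\cal A}(\psi)$ if and only if $\|q_kx\|<\psi(q_k)$ for infinitely many $k$. By (\ref{cf}), ${\cal A}(\psi)\subset{\cal B}(\psi)\subset{\cal A}(\psi^+)$. The same holds with $\psi^-$ in place of $\psi$. Therefore
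\[
\lambda({\cal A}(\psi^-))\leq\mu({\cal B}(\psi^-))\leq\mu({\cal A}(\psi))\leq\mu({\cal B}(\psi))\leq\lambda({\cal A}(\psi^+)).
\]
The series $\sum\psi^\pm(q)$ and $\sum\psi(q)$ converge or diverge together. Khinchine's theorem for $\lambda$ completes the proof.
\end{proofof}

\begin{proofof}{Theorem \ref{t3}}
We first prove that for any functions $f_n:{\mathbb N}\to{\mathbb R}$,
\begin{equation}\label{char}
\sup_nn{\rm E}[\min\{1,f_n^2(a_1)\}]<\infty\quad\Longrightarrow\quad\int\exp\Big({\rm i}\sum_{k=1}^nf_n(a_k)\Big)\,d(\mu-{\rm P})\to0.
\end{equation}
Reduce $f_n$ modulo $2\pi$ to $[-\pi,\pi]$ and subtract its mean. This changes the integral only by a factor of modulus one. So we may assume ${\rm E}[f_n(a_1)]=0$ and ${\rm E}[f_n^2(a_1)]\ll1/n$. In particular $f_n\to0$ pointwise. Any fixed number of initial terms is then negligible, so by (\ref{mix}) with $k=0$ we may replace ${\rm P}$ by $\lambda$ in the conclusion of (\ref{char}).

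Put $\tau=n/\beta$. Let $Z[s,t)$ be the sum of $f_n$ over the entries of the words $V_{s'}$ with $s\leq s'<t$. Steps 1 and 2 below hold for $\mu$, and hence for $\lambda$.

{\em Step 1: the beginning of the sum.} Take $M=L$. Let $Z_i^*$ be the largest absolute value of a partial sum of $f_n$ along $V_{\tau_i}\cdots V_{\tau_{i+1}-1}$. By (\ref{cf}), $k(t)\ll t$ for every $x$. So (\ref{max}) gives
\[
\lambda[Z_i^*>(\tau_i/n)^{1/4}]\ll(\tau_i/n)^{1/2}.
\]
Let $0<\epsilon<1$, and sum (\ref{dom}) over the $i\geq i_0$ with $\tau_i\leq\epsilon\tau$. We find that $|Z[\tau_{i_0},\epsilon\tau)|\ll\epsilon^{1/4}$ outside a set of $\mu$-measure at most
\[
O(\epsilon^{1/2})+\sum_{i\geq i_0}\delta_i+\mu\Big(\bigcup_{i\geq i_0}O_i^c\Big).
\]
Also $Z[0,\tau_{i_0})\to0$ pointwise as $n\to\infty$. Letting $n\to\infty$ and then $i_0\to\infty$ we get, with $C$ independent of $\epsilon$,
\[
\limsup_n\mu[\,|Z[0,\epsilon\tau)|>C\epsilon^{1/4}]\leq C\epsilon^{1/2}.
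\]

{\em Step 2: the end of the sum.} Let $\eta>0$ be small. By Theorem \ref{t1}, $k((1-\eta)\tau)\leq n\leq k((1+\eta)\tau)$ with $\mu$-probability tending to one. In that case $|\sum_{k\leq n}f_n(a_k)-Z[0,\tau)|$ is at most the oscillation of the partial sums of $f_n$ along the words $V_t$ with $|t-\tau|\leq\eta\tau$. By Lemma \ref{tv} this oscillation has asymptotically the same law under $\mu$ as under $\lambda$. Under $\lambda$ it exceeds $\eta^{1/4}$ with probability $O(\eta^{1/2})+o(1)$, by (\ref{max}) and $k(t)\sim\beta t$. Hence $\sum_{k\leq n}f_n(a_k)-Z[0,\tau)\to0$ in $\mu$-probability.

{\em Step 3: the main part.} It remains to compare the characteristic functions of $Z[\epsilon\tau,\tau)$ for fixed $\epsilon$. Fix $R\geq1$ and an even integer $k$. Divide $[\epsilon\tau,\tau)$ into $r$ equal intervals $[s_{j-1},s_j)$, with $r$ fixed and so large that Lemma \ref{tv} applies to any $k$ of them. Put
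\[
Z_j=Z[s_{j-1},s_j),\qquad\phi(z)=\max\{-R,\min\{z,R\}\},\qquad Y=\sum_{j=1}^r\phi(Z_j).
\]
For $l\leq k$, each term in the expansion of $Y^l$ is bounded and involves at most $k$ intervals. By Lemma \ref{tv},
\begin{equation}\label{mom}
\int Y^l\,d(\mu-\lambda)\to0,\qquad l\leq k.
\end{equation}

Let $Z_j'$ be the sum of $f_n(a_l)$ over $\beta s_{j-1}+\sqrt n<l\leq\beta s_j$. By (\ref{max}) and $k(t)\sim\beta t$, $Z_j-Z_j'\to0$ in $\lambda$-probability. By (\ref{mix}), the joint $\lambda$-law of the $Z_j'$ approaches in total variation the product of their ${\rm P}$-laws. These laws have mean zero and variance $O(1/r)$. Since $e^{\pm2\phi(z)}\leq1\pm2z+O_R(z^2)$, we obtain
\[
\limsup_n\int\frac{Y^k}{k!}\,d\lambda\leq2^{-k}\limsup_n\int\cosh(2Y)\,d\lambda\leq2^{-k}C_R,
\]
where $C_R$ does not depend on $k$ or $r$. We also get $\lambda[\,|Z_j|>R]\leq O(1/(rR^2))+o(1)$, and by Lemma \ref{tv} the same bound holds for $\mu$. So under both measures $Y=Z[\epsilon\tau,\tau)$ except with probability $O(R^{-2})+o(1)$. From (\ref{mom}) and $|e^{{\rm i}Y}-\sum_{l<k}({\rm i}Y)^l/l!|\leq Y^k/k!$ we conclude that
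\[
\limsup_n\Big|\int e^{{\rm i}Z[\epsilon\tau,\tau)}\,d(\mu-\lambda)\Big|\leq2^{1-k}C_R+O(R^{-2}).
\]
Letting $k\to\infty$ and then $R\to\infty$ shows that the left side is zero. Together with Steps 1 and 2 and $\epsilon\to0$, this proves (\ref{char}).

{\em Step 4: conclusion.} The theorem is trivial for constant $f$, so let $f$ be non-constant. Put $S_n=\sum_{k\leq n}f(a_k)$ and $K_n(c)=n{\rm E}[\min\{1,f^2(a_1)/c^2\}]$. Suppose that $c_n^{-1}(S_n-d_n)$ converges in law under one of the measures $\mu$, ${\rm P}$. We claim that $K_n(c_n)$ is bounded.

If not, $K_n(c_n)\to\infty$ along a subsequence. Along it choose $c_n'>c_n$ with $K_n(c_n')=1$; then $(c_n'/c_n)^2\geq K_n(c_n)$. For the other $n$ choose $c_n'\geq nc_n$ with $K_n(c_n')\leq1$. Then $c_n'\to\infty$ and $c_n'/c_n\to\infty$. So $(S_n-d_n)/c_n'\to0$ in probability under the measure in question, and by (\ref{char}) under ${\rm P}$ in either case. Theorem 1 of \cite{Sz}, which is Corollary \ref{c1}(i) with ${\rm P}$ in place of $\mu$, now gives $K_n(c_n')\to0$. This contradiction proves the claim.

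Thus (\ref{char}) applies to $f_n=\theta f/c_n$ for every real $\theta$. The characteristic functions of $c_n^{-1}(S_n-d_n)$ under $\mu$ and under ${\rm P}$ therefore have the same limit, and L\'evy's continuity theorem finishes the proof.
\end{proofof}

\end{document}
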